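\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title[Stability conditions at all volumes]{Stability conditions at all volumes on very general hyperk\"ahler varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
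\newcommand{\KK}{\mathcal K}
\newcommand{\Per}{\mathfrak P}
\newcommand{\tH}{\widetilde H}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\maketitle

\section{Introduction}

Bridgeland introduced stability conditions \cite{Br1} with a definite picture in mind: if $X$ has trivial canonical bundle, then its entire stringy K\"ahler moduli space should map to $\Stab(X)/\Aut\D(X)$. Stability conditions are now known to exist on every projective variety \cite{Li,LLL}, but the general constructions work near the large volume limit. In this paper I continue them to all volumes, away from an explicit discrete set, when $X$ is a very general polarised hyperk\"ahler variety of $K3^{[n]}$-type. There is no restriction on $n$ or on the type of the polarisation.

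\subsection{}
The model is the case of a K3 surface $S$. A central charge is then given by a vector $\Omega$ in the complexified algebraic Mukai lattice. Take one component of the set of $\Omega$ whose real and imaginary parts span a positive definite plane, and delete the hyperplanes orthogonal to classes of square $-2$. The main theorem of \cite{Br2} says that a component of $\Stab(S)$ is a covering space of what remains, and that the deck transformations are autoequivalences.

The proof rests on the inequality $v^2\geq-2$ for the Mukai vector of a stable object, which comes from Serre duality in dimension two. In higher dimensions Serre duality gives no such inequality, and a different method is needed.

\subsection{}\label{setup}
Let $X$ be a complex projective hyperk\"ahler variety, deformation equivalent to the Hilbert scheme of $n\geq2$ points on a K3 surface. Put $m=2n-2$. The extended Mukai space is
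\[\tH(X)=\QQ\alpha\oplus H^2(X,\QQ)\oplus\QQ\beta.\]
It carries the Beauville-Bogomolov-Fujiki form on $H^2$, while $\alpha$ and $\beta$ are isotropic, orthogonal to $H^2$, and satisfy $(\alpha,\beta)=-1$. For $z\in H^2(X,\C)$ put $\exp(z)=\alpha+z+\frac12z^2\beta$. The Looijenga-Lunts-Verbitsky algebra $\so(\tH(X))$ acts on $H^*(X,\QQ)$. Every isotropic vector $y\in\tH(X)_\C$ determines a class $y^{[n]}\in H^*(X,\C)$, and $y\mapsto y^{[n]}$ is an equivariant homogeneous polynomial map of degree $n$ with $\exp(z)^{[n]}=e^z$, see \cite{Ta,Be}.

Let $h$ be a primitive ample class. Assume that $(X,h)$ is \emph{very general}, meaning that it lies on no proper closed subvariety defined over $\bar\QQ$ of its component of the moduli space. Let $\gamma$ be the divisibility of $h$. Let the integer $j$ represent the class of $h/\gamma$ in the discriminant group of $H^2(X,\Z)$, which parallel transport from a Hilbert scheme identifies with $\Z/m$ up to an immaterial sign. Define $\Lambda\subset\tH(X)$ to be the lattice with basis
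\[\alpha_0=\alpha+\tfrac{n-1}4\beta,\qquad h/\gamma+\tfrac j2\beta,\qquad\beta,\]
and let $\chi\colon\Lambda\to\Z/m$ take these vectors to $n-1$, $j$ and $0$. Write $|\chi(a)|\in[0,n-1]$ for the least absolute value of a representative of $\chi(a)$.

\begin{defn}
A \emph{wall vector} is a primitive vector $a\in\Lambda$ with
\[-2-|\chi(a)|^2/m\leq a^2<0.\]
\end{defn}

Let $\Per\subset\Lambda_\C$ be the component containing $\exp(ih)$ of the set of vectors spanning a positive definite plane. Let $\Per_0\subset\Per$ be the complement of the hyperplanes orthogonal to wall vectors. These hyperplanes are locally finite in $\Per$, because $a^2\geq-(n+3)/2$.

Given $\Omega\in\Lambda_\C$, choose $\tau\in\Lambda^\perp_\C$ with $\tau^2=-\Omega^2$, and let $\Omega^{[n]}$ be the $\so(\Lambda^\perp)$-invariant part of $(\Omega+\tau)^{[n]}$. This is independent of the choice, since an invariant polynomial in $\tau$ is a polynomial in $\tau^2$. Set
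\begin{equation}\label{charge}
Z_\Omega(E)=-\int_X(\Omega^{[n]})^\vee\,\ch(E)\sqrt{\td_X},
\end{equation}
where $\vee$ acts by $(-1)^k$ on $H^{2k}$.

\begin{thm}\label{main}
Let $(X,h)$ be a very general polarised variety of $K3^{[n]}$-type.
\begin{itemize}
\item[(a)] There is a continuous family $\sigma_t\in\Stab(X)$, defined for $t\gg0$, which has central charges $Z_{\exp(ith)}$, tends to large volume (Definition \ref{large}), and makes all skyscraper sheaves semistable of phase $1$. Any two such families agree for $t\gg0$.
\item[(b)] Let $\Sigma$ be the connected component containing this family of the space
\[\{(\sigma,\Omega)\in\Stab(X)\times\Per_0:\sigma\text{ has central charge }Z_\Omega\}.\]
Then the projection $\Sigma\to\Per_0$ is a covering map.
\end{itemize}
\end{thm}

\subsection{}
Let $\Delta$ be the discrete set of points $z$ in the upper half-plane with $\exp(zh)\notin\Per_0$. If $\exp(zh)$ is orthogonal to the wall vector $a=r\alpha+kh+s\beta$, then $\operatorname{Re}z=k/r$ is rational and $(\operatorname{Im}z)^2h^2=-a^2/r^2\leq(n+3)/2$. Theorem \ref{main} therefore gives

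\begin{cor}
The family $\sigma_t$ extends to a holomorphic family of stability conditions over the universal cover of $\{\operatorname{Im}z>0\}\setminus\Delta$, with central charges
\[Z(E)=-\int_Xe^{-zh}\ch(E)\sqrt{\td_X}.\]
It has a single-valued branch on the region $(\operatorname{Im}z)^2h^2>(n+3)/2$, and this branch continues to arbitrarily small volume along every vertical line with irrational real part.
\end{cor}

The constant $(n+3)/2$ is the volume at which the central charge of $\OO_X$ vanishes. To pass to the quotient by autoequivalences, let $\Gamma$ be the group of isometries of $\Lambda$ preserving $\Per$ and $\chi$. Let $G$ be the group of pairs $(\Phi,\rho)\in\Aut\D(X)\times\Gamma$ which satisfy $Z_{\rho\Omega}\circ\Phi=Z_\Omega$ and preserve $\Sigma$.

\begin{thm}\label{auto}
The map $\Sigma/G\to\Per_0/\Gamma$ has finite fibres. In particular a finite cover of the curve $(\{\operatorname{Im}z>0\}\setminus\Delta)/\Gamma$ maps to $\Aut\D(X)\backslash\Stab(X)/\C$.
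\end{thm}

These results have limits. The method says nothing about special members of the family. I do not prove that $\Sigma$ is simply connected, or that every wall vector has to be deleted; I expect that those with $|\chi(a)|=1$ and $a^2=-1/m$ need not be.

\subsection{}
A hyperk\"ahler sigma model is expected to receive no instanton corrections. The classical central charge should thus be exact, and the theory should be singular only along certain hyperplanes in the period domain \cite{Di,SW}. Theorem \ref{main} is a form of this prediction.

The closest earlier results are as follows. Li \cite{Li} and Li, Liu, Liu, Macr\`i, Perry, Stellari and Zhao \cite{LLL} construct stability conditions near large volume on all projective varieties, and Cheng \cite{Ch} proves their full support property. Li, Macr\`i, Perry, Stellari and Zhao \cite{LMPSZ}, building on Liu \cite{Liu}, construct stability conditions on Hilbert schemes of certain Kummer surfaces. The principle that stability conditions pass from a special fibre to a very general one is stated in \cite[Theorem 5.14]{BMS}, where it is noted that this gives examples on very general varieties of $K3^{[n]}$-type. Sections \ref{generic} and \ref{kummer} prove the versions of these last two results that I need. The lattice theory rests on work of Taelman \cite{Ta}, Beckmann \cite{Be} and Markman \cite{Ma1}. The use of many different specialisations of one variety was suggested by \cite{Ma2,MSYZ}.

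The new step is to make such specialisations into an atlas. The derived category of the Hilbert scheme of a Kummer surface is an equivariant category of an abelian variety, so it has stability conditions at all volumes. Each way of specialising $\D(X)$ to such a category lifts an ellipse in the hyperbolic plane to $\Stab(X)$, and these ellipses cover the complement of $\Delta$. The difficulty is to match two lifts on an overlap, which may be far from any large volume limit of $X$. To do this I factor both specialisations through a variety of Picard number three. It has a Fourier-Mukai partner on which both families reach large volume, and there a uniqueness theorem applies.

\subsection*{Notation}
Varieties are smooth and projective. Fields have characteristic zero and the cardinality of the continuum, so the algebraically closed ones are isomorphic to $\C$. I write $\D(X)$ for the bounded derived category of coherent sheaves, and $\Stab(X)$ for the space of numerical stability conditions $(Z,\P)$ with the support property on the whole numerical Grothendieck group. By \cite{Br1} the central charge is a local coordinate on $\Stab(X)$. Hence two continuous families over a connected base with the same central charges coincide if they agree at one point. The distance between slicings \cite[Section 6]{Br1} is denoted $d$.

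A stability condition is \emph{rational} if $Z$ takes values in $\QQ[i]$. These are dense, and their hearts $\P((0,1])$ are noetherian \cite[Proposition 5.0.1]{AP}. On varieties of $K3^{[n]}$-type numerical and homological equivalence agree \cite{CM}.

\section{Uniqueness at large volume}

This section gives three criteria for two stability conditions to be equal. The first is a variant of \cite[Lemma 6.4]{Br1}; compare \cite{LMPSZ}.

\begin{lemma}\label{close}
Let $(Z,\P)$ and $(Z,\Q)$ be stability conditions with $\P(\leq\theta)\subset\Q(\leq\theta+1)$ and $\Q(\leq\theta)\subset\P(\leq\theta+1)$ for all $\theta$. Then $\P=\Q$.
\end{lemma}

\begin{pf}
Take $E\in\P(\leq\theta)$ and a triangle $A\to E\to B$ with $A\in\Q(>\theta)$ and $B\in\Q(\leq\theta)$. Then $A\in\Q((\theta,\theta+1])$. As $B[-1]\in\P(\leq\theta)$ one has $A\in\P(\leq\theta)$, and taking orthogonals in the first hypothesis gives $A\in\P(>\theta-1)$. If $A$ were nonzero, $Z(A)$ would lie in two disjoint half-planes. So $\P(\leq\theta)\subset\Q(\leq\theta)$, and the situation is symmetric.
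\end{pf}

The two inclusions in the next definition are essentially the Bayer and restriction properties of \cite{Li}.

\begin{defn}\label{large}
Let $L$ be a line bundle on $X$. A stability condition is \emph{$L$-large} if for all $\theta$
\[\P(>\theta)\otimes L\subset\P(>\theta),\qquad\P(>\theta)\otimes L^{-1}\subset\P(>\theta-1).\]
A family $\sigma_t$ \emph{tends to large volume} if for each globally generated $L$ it is $L$-large for $t\gg0$.
\end{defn}

\begin{lemma}\label{oneample}
Let $H$ be ample. If for each $k\geq1$ the family $\sigma_t$ is $H^k$-large for $t\gg0$, then it tends to large volume.
\end{lemma}

\begin{pf}
Resolve $L$ by a complex whose term in degree $-i$ is a sum of copies of $H^{-k_i}$, with $k_0=0$ and $k_i\geq0$. The part in degrees $[-\dim X,0]$ has $L$ as a direct summand. For $t\gg0$ and $i\leq\dim X$, tensoring with $H^{-k_i}[i]$ preserves $\P(>\theta)$. This gives the first inclusion. For the second, treat $L^{-1}[1]$ in the same way, now allowing $k_0>0$.
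\end{pf}

\begin{prop}\label{unique}
Let $X$ be a variety over $\C$ with nef canonical class, and let $L$ be very ample. In an $L$-large, locally-finite, numerical stability condition all skyscraper sheaves are semistable of the same phase. Two such stability conditions are equal if they have the same central charge and the same phase of skyscrapers.
\end{prop}

\begin{pf}
For curves this follows from \cite[Theorem 9.1]{Br1} and \cite[Theorem 2.7]{Mac}. Suppose $\dim X\geq2$, and let $i\colon Y\to X$ be the smooth zero locus of a section $s$ of $L$. Tensoring with $i_*\OO_Y=[L^{-1}\to\OO_X]$ preserves every $\P(>\theta)$. By \cite[Corollary 2.2.2]{Po} the categories $\{F:i_*F\in\P(\theta)\}$ therefore define a stability condition on $Y$, and it is $L|_Y$-large. Every point lies on some such $Y$, and any two of them meet. The first claim follows by induction.

Let $(Z,\P)$ and $(Z,\Q)$ be as in the second claim. By induction they agree on objects $i_*F$, for every $Y$. Let $E\neq0$, and let $A\to E$ be its first Harder-Narasimhan factor for $\P$, of phase $\theta$. Choose $Y$ through a point $x$ of the support of $A$, and form the triangle
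\[C\longrightarrow A\xrightarrow{\ s\ }A\otimes L.\]
Then $C\in\P(\geq\theta-1)$. Since $C$ is pushed forward from $Y$, also $C\in\Q(\geq\theta-1)$.

Suppose the composite $C\to E$ is zero. Then $A\to E$ extends to $A\otimes L\in\P(\geq\theta)$, and this extension factors through $A$. So $s\colon A\to A\otimes L$ has a left inverse. This is impossible, because $s$ acts by zero on the derived fibre of $A$ at $x$. Hence $\phi^+_\Q(E)\geq\phi^+_\P(E)-1$. By symmetry Lemma \ref{close} applies.
\end{pf}

Let $k\subset F$ be a field extension and $X$ a variety over $k$. By \cite[Theorem 12.17]{BLM} a stability condition $\sigma$ on $X$ has a base change $\sigma_F$, for which pullback preserves semistability and phases. The category $\P_F(\leq\theta)$ is the right orthogonal to the pullback of $\P(>\theta)$. Equivalently, it consists of the objects whose pushforward to $X$ is a filtered colimit of objects of $\P(\leq\theta)$. It follows that base change preserves $L$-largeness and distances.

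\begin{lemma}\label{fields}
If $k\subset F$ are algebraically closed, then $\sigma\mapsto\sigma_F$ is a homeomorphism $\Stab(X)\to\Stab(X_F)$.
\end{lemma}

\begin{pf}
Only surjectivity needs proof. Take $\tau=(Z,\Q)\in\Stab(X_F)$ and $E\in\D(X)$. Spread out a truncation triangle $A\to E_F\to B$ over an integral $k$-scheme $T$ of finite type, with generic point $\eta$. The set of points $(v,v')\in T\times T$ with $\Hom^{\leq0}(A_v,B_{v'})=0$ is open and meets the diagonal. So it contains $(v,v)$, $(v,\eta)$ and $(\eta,v)$ for some closed point $v$. These vanishings give an isomorphism $(A_v)_F\cong A$ over $E_F$. Thus $\tau$ restricts to a stability condition $\sigma$ on $X$.

To prove $\tau=\sigma_F$, restrict to intermediate fields to reduce to the case of transcendence degree one. Clearly $\Q(\leq\theta)\subset\P_F(\leq\theta)$. An object $E\in\P_F(\leq\theta)$ comes from an object $E'$ over a finite extension of some field $k(s)$. It is then a direct summand of the cone of $s\otimes1-1\otimes s$ acting on $E'\otimes_kF$, and $E'\otimes_kF$ is a filtered colimit of objects of $\Q(\leq\theta)$. Hence $E\in\Q(\leq\theta+1)$, and Lemma \ref{close} applies.
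\end{pf}

From now on I enlarge algebraically closed base fields without comment.

\section{Passing to the generic fibre}\label{generic}

Let $k$ be algebraically closed, and let $R=k[[t_1,\dots,t_l]]$ have fraction field $K$. Let $\X$ be smooth and projective over $R$, with special fibre $X$ of $K3^{[n]}$-type. The aim of this section is to move stability conditions from $X$ to $\X_{\bar K}$. It will matter that the result is independent of the coordinates $t_i$. The first step uses elementary modifications, as in Langton's argument and \cite{AP}.

\begin{lemma}\label{tstr}
Fix a bounded t-structure on $\D(X)$ with noetherian heart. The objects $\E\in\D(\X)$ with $\E|_X\in\D^{\leq0}$ form the aisle of a bounded t-structure with noetherian heart $\A$.

Let $t\in R$ be a regular parameter, $i\colon\X'\to\X$ the divisor $t=0$, and $\A'$ the corresponding heart on $\X'$. Call $\E$ \emph{flat} if $i^*\E\in\A'$. Then $\A$ is the extension closure of the flat objects and of $i_*\A'$. Each object of $\A$ has a flat subobject whose quotient is killed by a power of $t$.
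\end{lemma}

\begin{pf}
By induction on $l$ the heart $\A'$ exists. Define $\A$ to be the stated extension closure. There are no negative Ext groups between flat objects, by Nakayama's lemma. The same vanishing for the other generators follows from adjunction, the formula $i^!=i^*[-1]$, and the triangle $C[1]\to i^*i_*C\to C$.

Suppose $i^*\E$ has cohomology in degrees $[-a,0]$ with respect to $\A'$. If $a=0$ then $\E$ is flat. Otherwise put $\E_0=\E$ and $C_j=H^0(i^*\E_j)$, and let $\E_{j+1}$ be the fibre of $\E_j\to i_*C_j$. The long exact sequence gives
\[0\to H^{-1}(i^*\E_{j+1})\to H^{-1}(i^*\E_j)\to C_j\to C_{j+1}\to0.\]
It also shows that $i^*\E_{j+1}\to i^*\E_j$ is zero on $H^0$ and an isomorphism in degrees $<-1$. As $\A'$ is noetherian, $C_j\to C_{j+1}$ is an isomorphism for all $j$ from some $j_0$ on. So the homotopy limit $\E_\infty$ of the $\E_j$ satisfies $i^*\E_\infty=\tau_{<0}i^*\E_{j_0}$.

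For every perfect complex $P$ on $\X$, the complex $\RHom(P,\E_\infty)$ is derived $t$-complete and perfect modulo $t$. It is therefore perfect over $R$, and so $\E_\infty\in\D(\X)$. The cone of $\E_\infty\to\E_{j_0}$ is flat. Hence the cone of $\E_\infty\to\E$ lies in $\A$, and has a flat subobject with torsion quotient. Induction on $a$ shows that $\E$ is filtered by objects of $\A[a],\dots,\A[1],\A$ in this order. By \cite[Lemma 3.2]{Br1} this proves everything except noetherianity.

Let $B_1\twoheadrightarrow B_2\twoheadrightarrow\cdots$ be surjections in $\A$. Each object $t^jB_a/t^{j+1}B_a$ is a quotient of the noetherian object $B_1/tB_1=i_*H^0(i^*B_1)$, by a subobject which increases with both $a$ and $j$. So there is an $a$ such that $B_a/t^j\cong B_b/t^j$ for all $b\geq a$ and all $j$. The kernel $N$ of $B_a\to B_b$ then lies in $t^jF$ for all $j$, where $F\subset B_a$ is flat with torsion quotient. As $t$ is injective on $F$, the inclusion $N\to F$ is infinitely divisible by $t$ in the finite $R$-module $\Hom(N,F)$. Hence $N=0$.
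\end{pf}

Specialisation identifies the $\ell$-adic cohomology of $\X_{\bar K}$ with that of $X$, and the Galois group of $K$ acts trivially on it. Thus $\X_K$ and $\X_{\bar K}$ have the same rational numerical Grothendieck group, and it is a subspace of that of $X$.

\begin{thm}\label{gen}
There is a continuous map $\Stab(X)\to\Stab(\X_{\bar K})$, written $\sigma\mapsto\sigma^{\gen}$, which restricts the central charge. The stability condition $\sigma^{\gen}$ is the base change of one on $\X_K$ with
\begin{equation}\label{aisle}
\P^{\gen}(>\theta)=\{\E_K:\E\in\D(\X),\ \E|_X\in\P(>\theta)\}.
\end{equation}
In particular, if $L$ is a line bundle on $\X$ and $\sigma$ is $L$-large, then so is $\sigma^{\gen}$.
\end{thm}

\begin{pf}
Write $\U_\theta$ for the right side of \eqref{aisle}, and suppose first that $\sigma$ is rational. The category $\D(\X_K)$ is obtained from $\D(\X)$ by tensoring morphisms with $K$. By Lemma \ref{tstr}, $\U_0$ is therefore the aisle of a bounded t-structure with noetherian heart $\A_K$.

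A nonzero object of $\A_K$ has a flat model $\E$. The support of $\E$ surjects onto $\operatorname{Spec}R$, so $i^*\E\in\A'$ has nonzero generic fibre. By induction on $l$ it follows that $Z$ is a stability function on $\A_K$. As $\A_K$ is noetherian and $\operatorname{Im}Z$ is discrete, \cite[Propositions 2.4 and 5.3]{Br1} give a stability condition $(Z,\P^{\gen})$.

Take $\theta\in(0,1)$ with $e^{i\pi\theta}\in\R\cdot\QQ[i]$. The same argument applies to $\sigma$ rotated by $\theta$. Since $\U_1\subset\U_\theta\subset\U_0$, the aisle $\U_\theta$ is obtained by tilting at a torsion pair in $\A_K$. The central charge has phase in $(\theta,1]$ on the torsion class, and in $(0,\theta]$ on the torsion-free class. These classes are closed under quotients and subobjects respectively, so they equal $\P^{\gen}((\theta,1])$ and $\P^{\gen}((0,\theta])$. This proves \eqref{aisle} for a dense set of $\theta$. It follows for all $\theta$, because each side is the union of its values at the numbers $\theta'>\theta$.

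Consequently $d(\sigma_1^{\gen},\sigma_2^{\gen})\leq d(\sigma_1,\sigma_2)$ for rational $\sigma_1,\sigma_2$. Locally on $\Stab(X)$ there is an $\epsilon>0$ such that every $Z'$ within $\epsilon$ of $Z$ is the central charge of some $\sigma'$ with $d(\sigma,\sigma')<1/4$. If $E$ is semistable in $\sigma^{\gen}$, it follows that $\operatorname{Re}(Z'(E)/Z(E))>0$ for all such rational $Z'$. This gives the support property, with a locally uniform constant.

Finally let rational $\sigma_j$ converge to an arbitrary $\sigma$. By \cite[Theorem 7.1]{Br1}, for large $j$ one can deform $\sigma_j^{\gen}$ to the central charge of $\sigma$, through a distance tending to zero. By Lemma \ref{close} the result $\sigma^{\gen}$ is independent of $j$. Formula \eqref{aisle} passes to the limit, and implies continuity.
\end{pf}

\section{Marked varieties}

Here I apply Theorem \ref{gen} to families along which given classes stay algebraic. Three known facts about complex projective varieties of $K3^{[n]}$-type will be used.

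\smallskip\noindent(T) \cite[Section 4]{Ta}. For an equivalence $\Phi\colon\D(X)\to\D(Y)$ there is a Hodge isometry $g\colon\tH(X)\to\tH(Y)$ such that the cohomological action $\Phi^H$ intertwines the two Lie algebra actions by conjugation with $g$, and $\Phi^H(y^{[n]})=\pm(gy)^{[n]}$ with a constant sign. Recall also that $\Phi^H$ preserves the pairing $\int a^\vee b$.

\smallskip\noindent(B) \cite[Sections 5, 7 and 9]{Be}. Let $S$ be a K3 surface and $2\delta$ the exceptional divisor of $S^{[n]}$. Embed the Mukai lattice $\tH(S,\Z)$ in $\tH(S^{[n]})$ by extending the usual map on $H^2$, sending the point class to $\beta$ and $1$ to $\exp(-\delta/2)$. There is an orthogonal sum
\[M=\tH(S,\Z)\oplus\Z\delta^*,\qquad\delta^*=\delta/m+\beta/2,\qquad(\delta^*)^2=-1/m.\]
Let $\chi\colon M\to\Z/m$ be the coefficient of $\delta^*$. Its kernel $M_0$ is Beckmann's even lattice, and $M=M_0^\vee$. Through the equivalence $\D(S^{[n]})\cong\D_{\mathfrak S_n}(S^n)$ of \cite{BKR,Ha}, an autoequivalence $\psi$ of $\D(S)$ induces one of $\D(S^{[n]})$ \cite{Pl}, for which one can take $g=\psi^H\oplus1$ in (T). Tensoring with a line bundle acts by an Eichler transvection fixing $\beta$. If $\NS(S)$ contains a hyperbolic plane, every product of Eichler transvections of the algebraic part of $M_0$ comes from an autoequivalence.

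\smallskip\noindent(W) \cite{BHT,Mo}. The ample cone is one of the chambers into which the positive cone is cut by the hyperplanes orthogonal to certain integral classes $b$, called wall divisors. These satisfy $-B\leq b^2<0$ for an integer $B$ depending only on $n$. Being a wall divisor is invariant under deformations along which $b$ stays algebraic.

\smallskip
Under parallel transport, the lattice $\Lambda$ of Section \ref{setup} is the intersection of $M$ with the span of $\alpha,h,\beta$, and the two maps $\chi$ agree. Note also that $(M\cap\beta^\perp)/\Z\beta=H^2(\Z)^\vee$.

\begin{lemma}\label{torelli}
Let $N$ be a free abelian group of rank at most three, with a rational form of signature $(1,*)$, a map $\chi\colon N\to\Z/m$, and a vector $f$ of positive square. Consider varieties of $K3^{[n]}$-type with a primitive isometric embedding $N\to H^2(\Z)^\vee$ by algebraic classes, which preserves $\chi$ up to sign and makes $f$ ample. These form an irreducible family.
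\end{lemma}

\begin{pf}
Write $H^2(\Z)=v^\perp$ in the even unimodular lattice of signature $(4,20)$, where $v^2=m$. The vectors $x+kv/m$ with $x\in N$ and $k\equiv\chi(x)$ form a primitive sublattice of rank at most four, which depends only on $(N,\chi)$. Its embedding is unique up to isometry \cite[Theorem 1.14.4]{Ni}. Its complement contains a vector of square $2$, so by using a reflection the isometry can be made to preserve orientation. Thus two embeddings of $N$ differ by an orientation-preserving isometry of $H^2(\Z)$ acting by $\pm1$ on the discriminant group. Such isometries are monodromy operators, and the claim follows from the global Torelli theorem \cite[Sections 1, 7 and 9]{Ma1}.
\end{pf}

\begin{defn}
Let $V$ be a rational quadratic space, and let $X$ be of $K3^{[n]}$-type over an algebraically closed field. A \emph{$V$-marking} of $X$ is an isometric embedding $V\to\QQ\alpha\oplus\NS(X)_\QQ\oplus\QQ\beta$ whose image contains $\alpha$, $\beta$ and an ample class. An equivalence $\Phi$ between the derived categories of two $V$-marked varieties is \emph{marked} if $\Phi^H(y^{[n]})=y^{[n]}$ for all isotropic $y\in V$.
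\end{defn}

A marking by a lattice means a marking by its rational span. For $\Omega\in V_\C$ define $Z_\Omega$ by \eqref{charge}, with $V$ in place of $\Lambda$. The class $\Omega^{[n]}$ is a polynomial in divisor classes and the dual of the Beauville-Bogomolov-Fujiki form, and that form is determined by the cup product. So $Z_\Omega$ does not depend on an identification of the base field with $\C$. The same is true of the notion of marked equivalence, which involves only algebraic classes. For a marked equivalence the isometry $g$ of (T) is $\pm1$ on $V$, so marked equivalences preserve every $Z_\Omega$.

The universal formal deformation of $X$ along which $V$ stays algebraic is a smooth projective family over a power series ring. Let $X^V$ be its geometric generic fibre, which is again $V$-marked. Write $\sigma^V$ for $\sigma^{\gen}$.

\begin{prop}\label{marked}
The construction $\sigma\mapsto\sigma^V$ commutes with extension of the base field, and has the following properties.
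\begin{itemize}
\item[(a)] Let $V\subset V_1$ be markings of $X$. If $\sigma$ has central charge $Z_\Omega$ with $\Omega\in(V_1)_\C$, then $\sigma^V$ has central charge $Z_{\Omega'}$, where $\Omega'$ is the orthogonal projection of $\Omega$ to $V_\C$.
\item[(b)] For such markings there is an isomorphism $(X^{V_1})^V\cong X^V$, over a common field, which identifies $(\sigma^{V_1})^V$ with $\sigma^V$ for all $\sigma$.
\item[(c)] A marked equivalence $\Phi\colon\D(X)\to\D(Y)$ induces a marked equivalence $\D(X^V)\to\D(Y^V)$ which takes $\sigma^V$ to $(\Phi\sigma)^V$ for all $\sigma$.
\end{itemize}
\end{prop}

\begin{pf}
For the first claim and for (b) one may assume by continuity that $\sigma$ is rational. It is then enough to check that pullback from $K$ preserves hearts. Indeed, every object of the heart over $\bar K$ is a summand of one defined over $K$, and Lemma \ref{fields} deals with further extensions. The first claim now follows by induction from the description of $\A$ in Lemma \ref{tstr}.

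(a) The Mukai vector of an object on $X^V$ stays of Hodge type along the whole deformation. It is therefore killed by the operators which act as $p-q$ on $H^{p,q}$ of the nearby fibres. These operators span $\so(V^\perp)_\C$. So the pairing of the Mukai vector with $y^{[n]}$ depends only on the projection of the isotropic vector $y$ to $V_\C$.

(b) Suppose first that $V$ has codimension one in $V_1$. Let $R$ be the deformation ring for $(X,V)$, so that the one for $(X,V_1)$ is $R/t$ for a regular parameter $t$. Let $R_1$ be the deformation ring for $(X^{V_1},V)$. The map from $\operatorname{Spec}R_{(t)}$ to the moduli stack of $V$-marked varieties is regular, hence formally smooth. So the family over $R_1$ is pulled back along a local homomorphism $R_{(t)}\to R_1$. This is injective, because $V_1$ does not stay algebraic over $R_1$. An object of $\A_K$ has a model $\E$ which is flat with respect to $t$. The special fibre of $\E_{R_1}$ lies in the heart of $\sigma^{V_1}$, so by Lemma \ref{tstr} its generic fibre lies in the heart of $(\sigma^{V_1})^V$.

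In general choose $V\subset V'\subset V_1$ with $V$ of codimension one in $V'$. By induction
\[\sigma^V=(\sigma^{V'})^V=((\sigma^{V_1})^{V'})^V=(\sigma^{V_1})^V.\]

(c) This is a standard deformation of a kernel; compare \cite{HMS,Ma2}. Identify the field with $\C$. By the local Torelli theorem, the isometry $g$ on $V^\perp$ identifies the two deformation spaces. It conjugates the operators $p-q$ of corresponding fibres. By (T) the Chern character of the kernel $P$ of $\Phi$ therefore stays of Hodge type.

The kernel is semiregular. Indeed, $HH^2(X)\cong\Ext^2(P,P)$ because $\Phi$ is an equivalence. The semiregularity map is the trace to Hochschild homology \cite{BF}, and sends $\xi\in HH^2(X)$ to the class of the map $\Phi_*\circ(\xi\cap-)\colon HH_*(X)\to HH_*(Y)$. This is nonzero for $\xi\neq0$, since $HH_*(X)$ is free over $HH^*(X)$ when the canonical bundle is trivial.

A semiregular perfect complex whose Chern character stays of Hodge type deforms to all orders \cite{Pr}. By \cite[Proposition 3.6.1]{Lie} the kernel extends over $R$, and by Nakayama's lemma it defines an equivalence there. This commutes with restriction to fibres, so \eqref{aisle} gives the result.
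\end{pf}

\section{Hilbert schemes of Kummer surfaces}\label{kummer}

This section describes the special fibres. Let $A$ be a complex abelian surface of Picard number four. It is a product of two isogenous elliptic curves with complex multiplication \cite{SM}. Recall that $\sigma$ has a \emph{mass-Hom bound} if for every $P$ there is a constant $C$ with $\dim\Hom(P,E)\leq C\,m_\sigma(E)$ for all $E$. This implies the support property on the whole numerical Grothendieck group \cite[Theorem A]{Ch}.

\begin{prop}\label{abelian}
For each $z\in\NS(A^n)_\C$ with ample imaginary part there is a unique $\tau_z\in\Stab(A^n)$ with central charge $-\int e^{-z}\ch$ and skyscrapers of phase $1$. It depends continuously on $z$ and has a mass-Hom bound. If $z_t/t$ converges to a class with ample imaginary part, then $\tau_{z_t}$ tends to large volume.
\end{prop}

\begin{pf}
On a product of elliptic curves a numerical stability condition is determined by its central charge and the phase of skyscrapers \cite[Theorem 1.1]{LMPSZ}. Let $C$ be an elliptic factor of $A$, and let $H_j$ be the fibre classes on $C^{2n}$. By \cite{Liu} and \cite[Theorem 4.5]{LMPSZ}, $\tau_z$ exists on $C^{2n}$ for $z=i\sum H_j$, with the support property for the lattice of intersection numbers with monomials in the $H_j$.

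Stability conditions can be twisted by line bundles, and induced in both directions along isogenies \cite[Section 2 and Theorem 3.5.1]{Po}; see also \cite[Section 5]{Li}. So the set of $z=\sum z_jH_j$ for which $\tau_z$ exists is open, and invariant under rational translations and under scaling each $z_j$ by a rational square. It thus contains every such $z$ with all $\operatorname{Im}z_j>0$.

By uniqueness this connected family is preserved, up to the action of $\C$, by the twists $\OO(H_j)$ and by the Fourier transform. These functors therefore change masses by bounded factors \cite[Proposition 8.1]{Br1}. Mass is subadditive in triangles \cite{Ik}, so the Koszul resolution of the origin gives $m(E\otimes\OO_0)\leq\text{const}\cdot m(E)$. The left side is the total dimension of the derived fibre of $E$ at $0$. Applying the Fourier transform bounds $\dim\Hom^*(\OO(k\sum H_j),E)$ in the same way. These line bundles generate, so there is a mass-Hom bound.

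One can now deform $z$ in all directions. Isogenies and rational translations generate a dense subgroup of a group acting transitively on the tube domain, so $\tau_z$ exists for all $z$. An isogeny $A^n\to C^{2n}$ transfers the family to $A^n$, together with the mass-Hom bound, which is constant on connected components.

Let $H$ be a product polarisation on $A^n$. Tensoring with $H$ preserves $\P(>\theta)$ by \cite[Lemma 2.3]{Li}. Pushforward along multiplication by $k$ induces $\tau_{k^2z}$ from $\tau_z$. Taking $k^2\leq t\leq4k^2$ gives, for fixed $N$,
\[d(\tau_{z_t},\tau_{z_t+NH})\leq d(\tau_{z_t/k^2},\tau_{(z_t+NH)/k^2})\longrightarrow0.\]
The last claim now follows from Lemma \ref{oneample}.
\end{pf}

Let $S$ be the Kummer surface of $A$ and put $X_A=S^{[n]}$. The McKay correspondence \cite{BKR,Ha} identifies $\D(S)$ with the $\pm1$-equivariant category of $A$, and $\D(X_A)$ with the equivariant category of $A^n$ for the group $\{\pm1\}^n\rtimes\mathfrak S_n$. A line bundle on $A/{\pm1}$ induces one on $X_A$, whose action corresponds to that of its $n$-fold box power on $A^n$. Call the induced bundle \emph{orbi-ample} if the original is very ample. Extending linearly gives a map $\NS(A)_\C\to\NS(X_A)_\C$, written $z\mapsto z'$.

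Let $W=H^{\mathrm{ev}}(A,\Z)$ with its Mukai pairing $\la-,-\ra$, and let $u_0\in W$ be the point class. Forgetting and inducing equivariant structures give adjoint maps
\[r\colon M\to W,\qquad\iota\colon W\to M,\]
where $r(\delta^*)=0$. They satisfy $r\iota=2$ and $\iota(u_0)=\beta$. They are defined on topological K-theory, so they do not change as the complex structure of $A$ varies. The space $K_\R=\ker r\otimes\R$ is negative definite; write $|k|^2=-k^2$ on it. If $\kappa$ is the orthogonal projection to $K_\R$, then
\begin{equation}\label{norm}
x=\tfrac12\iota r(x)+\kappa(x),\qquad x^2=\tfrac12\la rx,rx\ra-|\kappa(x)|^2.
\end{equation}

Choose a basis $u_i,u_i'$ $(0\leq i\leq3)$ of $W$ consisting of four orthogonal hyperbolic pairs with $\la u_i,u_i'\ra=1$. Take $u_0'=-1\in H^0$, and $u_i'=\theta_0\wedge\theta_i$ for $i\geq1$, where $\theta_0,\dots,\theta_3$ is a basis of $H^1(A,\Z)$. Let $I$ be the isotropic sublattice spanned by $u_0',u_1',u_2'$.

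\begin{lemma}\label{roots}
The map $r$ is surjective and $\iota(W)\subset M$ is primitive. For every nonzero $c\in I/2I$ and every integer $j$ there is an $x\in M$ with $r(x)\equiv c\bmod2W$, $\chi(x)=j$ and $|\kappa(x)|^2=2+j^2/m$.
\end{lemma}

\begin{pf}
A primitive decomposable class $l\in H^2(A,\Z)$ is the class of an elliptic subgroup $C$ for a suitable complex structure. The sheaves $\OO_0$, $\OO_C$, $\OO_A$ and $\OO_A(C)$ have equivariant structures. They are then spherical, because $-1$ acts on their $\Ext^1$ groups without invariants. So there are classes of square $-2$ in $\tH(S,\Z)$ which $r$ maps to the isotropic vectors $u_0$, $l$, $1$ and $1+l$. These vectors span $W$, so $r$ is surjective on the unimodular lattice $\tH(S,\Z)$ and its adjoint is primitive. They also represent all nonzero classes of $I/2I$. Add $j\delta^*$ and use \eqref{norm}.
\end{pf}

Let $Q\subset W_{\alg}\otimes\C$ be the set of nonzero multiples of the vectors $e^z$ with $\operatorname{Im}z$ ample. It is one of the two conjugate components of the set of isotropic vectors spanning a positive plane. Since $\iota$ commutes with twisting, $\iota(e^z)=2\exp(z_0+z')$ for a fixed rational class $z_0$.

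A \emph{symmetry} of $X_A$ will mean an autoequivalence $\Theta$ together with an orientation-preserving Hodge isometry $g$ of $(M,\chi)$, such that $\Theta^H(y^{[n]})=(gy)^{[n]}$. The sign in (T) can always be removed by a shift.

\begin{prop}\label{orbifold}
There is a continuous family $\sigma_y\in\Stab(X_A)$ over the universal cover of $Q$, with central charges $Z_{\iota y}$ and the following properties.
\begin{itemize}
\item[(a)] Suppose $y_t$ is a multiple of $e^{z_t}$, where $z_t/t$ converges to a class with ample imaginary part. If $H$ is orbi-ample then $\sigma_{y_t}$ is $H$-large for $t\gg0$.
\item[(b)] Suppose $u\in W_{\alg}$ is isotropic and $\la u,W_{\alg}\ra=\Z$. There are a symmetry $(\Theta,g)$ and an isometry $\psi$ of $W$ preserving $Q$, such that $\psi(u)=u_0$, $g\iota=\iota\psi$, and $\Theta\sigma_y=\sigma_{\psi y}$ up to shift.
\end{itemize}
\end{prop}

\begin{pf}
Use the same class $z$ on each factor of $A^n$. By uniqueness $\tau_z$ is invariant under the finite group, so it induces a stability condition on $X_A$ through the forgetful functor \cite[Section 2.2]{Po}. This inherits the mass-Hom bound and the large volume property. The action of $\C$ extends the family over the universal cover of $Q$.

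Up to a constant the central charge is $F(\iota y,E)$, where $F(x,E)$ is the pairing of $x^{\boxtimes n}$ with the Mukai vector of the image of $E$ in $\D(S^n)$. I claim that $F(x,E)=cZ_x(E)$ for all isotropic algebraic $x\in\tH(S,\C)$, with $c\neq0$ constant. For $x=\beta$ both sides are nonzero multiples of the rank of $E$, and this defines $c$. By (T) and (B), both sides are invariant under a subgroup of index at most two in $\Aut\D(S)$. The orbit of $\beta$ under this subgroup is Zariski dense in the projective quadric, which proves the claim. Normalise the family using the action of $\C$.

For (b), note that $W_{\alg}$ contains two orthogonal hyperbolic planes. By Eichler's criterion \cite[Proposition 3.3]{GHS}, $u$ is taken to $u_0$ by a product $\psi$ of transvections based at $u_0$ and $u_0'$. These are induced by twists by symmetric line bundles, and by their conjugates under the Fourier transform. Those functors commute with $-1$, so they lift to $\D(S)$ and then to $\D(X_A)$ \cite{Pl}. The lift $\Theta$ covers $\psi^{\boxtimes n}$, which preserves the family by the uniqueness in Proposition \ref{abelian}.
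\end{pf}

A symmetry is \emph{special} if it is one of those in (b) followed by a line bundle twist.

\section{Charts and frames}

This section contains the lattice theory. Fix $(\Lambda,\chi)$ as in Section \ref{setup}. Let $\HH$ be the hyperbolic plane of negative lines in $\Lambda_\R$, and map $\Per\to\HH$ by sending $\Omega$ to its real orthogonal. This is a $\operatorname{GL}^+(2,\R)$-bundle. For a linear map $k\colon\Lambda\to K_\R$ put
\[\HH(k)=\{\R w:w^2+|k(w)|^2<0\}.\]
This is a convex open subset of $\HH$.

Choose a prime $p\equiv-1$ modulo $8\cdot B!\cdot mh^2$, where $B$ is as in (W). By quadratic reciprocity none of the numbers $-h^2,-2h^2,\dots,-Bh^2$ is a square modulo $p$. Put $\mu=mp$, and let $\Gamma(\mu)\subset\Gamma$ be the subgroup acting trivially on $\Lambda/\mu\Lambda$.

\begin{defn}
An \emph{enlargement} is a group $\Lambda_1=\Lambda\oplus\Z e\oplus\Z f$, with a form extending that of $\Lambda$ and with $\chi(e)=\chi(f)=0$, such that
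\begin{itemize}
\item[(a)] $e^2=(e,f)=0$, $f^2\in4\Z_{>0}$ and $(e,\Lambda)=\Z$,
\item[(b)] $(e-\beta,\Lambda_1)\subset\mu\Z$ and $(f,\Lambda_1)\subset\mu\Z$,
\item[(c)] the projection of $-e+if$ to $\Lambda_\C$ lies in $\Per$.
\end{itemize}
It is \emph{adapted} to $k\colon\Lambda\to K_\R$ if the form $x^2+|k(x)|^2$ on $\Lambda_1$, where $k(e)=k(f)=0$, has signature $(2,3)$.
\end{defn}

Let $A$ be as in Section \ref{kummer}, and let $\varphi\colon\Lambda\to M_{\alg}$ be an isometric embedding preserving $\chi$. Put $\nu=r\varphi$, and suppose that $\HH_\varphi=\HH(\kappa\varphi)$ is nonempty. Define $\pi\colon Q\to\Lambda_\C$ by $(\pi(y),x)=\la y,\nu x\ra$. Thus $\pi(y)$ is the projection of $\iota y$.

\begin{lemma}\label{projection}
After possibly replacing $A$ by its complex conjugate, $\pi$ maps $Q$ onto the part of $\Per$ over $\HH_\varphi$. Its fibres are connected, and each contains a point where $\pi$ is a submersion.
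\end{lemma}

\begin{pf}
By \eqref{norm}, $\nu(\Lambda_\R)$ has signature $(2,1)$, and its negative lines correspond to the points of $\HH_\varphi$. Its complement $T$ in $W_{\alg}\otimes\R$ is negative definite of dimension three. Write $y=y_1+\tau$ accordingly. Giving $y_1$ is the same as giving $\pi(y)$, and $y_1$ spans a positive plane precisely when the real orthogonal of $\pi(y)$ is a line in $\HH_\varphi$. If $y$ spans a positive plane then so does $y_1$.

Conversely, fix such a $y_1$, and identify $T_\C$ with $\C^3$ carrying minus the standard form. Then $y$ is isotropic and spans a positive plane if and only if
\[\textstyle\sum\tau_i^2=\la y_1,y_1\ra,\qquad\sum|\tau_i|^2<\la y_1,\bar y_1\ra.\]
Since $|\la y_1,y_1\ra|<\la y_1,\bar y_1\ra$, this set is a disc bundle over a two-sphere, or a truncated cone. It is connected, and $\pi$ is a submersion where $\tau\neq0$. Conjugating $A$ exchanges $Q$ and $\bar Q$, which settles the orientation.
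\end{pf}

\begin{defn}
A \emph{chart} is a pair $(A,\varphi)$ as above, with $\pi(Q)\subset\Per$, such that $\nu$ extends to a primitive embedding $\Lambda^\flat\to W$. Here either $\Lambda^\flat=\Lambda$ (an \emph{ordinary} chart), or $\Lambda^\flat=\Lambda+\frac12\Z\beta$ and $\kappa\varphi(\rho\beta)=0$ for a given $\rho\in\Gamma(\mu)$ (a \emph{cusp} chart at $\rho$).

A \emph{frame} for a chart is a pair $\bar e,\bar f\in W_{\alg}$ such that $\nu(\Lambda^\flat)\oplus\Z\bar e\oplus\Z\bar f\subset W$ is primitive of rank five, and such that $e=\iota\bar e$ and $f=\iota\bar f$ make $\Lambda_1=\varphi(\Lambda)\oplus\Z e\oplus\Z f$ an enlargement.
\end{defn}

\begin{lemma}\label{nowalls}
In any chart $\kappa\varphi$ has rank at least two. For any frame, $\Lambda_1\subset M$ is primitive, and no vector of $\Lambda_1$ orthogonal to $e$ or to a vector of $\Gamma(\mu)\beta$ has square in $\{-1,\dots,-B\}$.
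\end{lemma}

\begin{pf}
If $x\in\Lambda$ and $\kappa\varphi(x)=0$, then $\varphi(x)\in\iota(W)$ and so $\nu(x)\in2W$. But $\nu$ has rank at least two modulo $2$. This proves the first claim.

Suppose $y\in M$ lies in the span of $\Lambda_1$. Applying $r$ shows that $y\in\varphi(\Lambda^\flat)+\frac12\Z e+\frac12\Z f$. So modulo $\Lambda_1$ one may assume that $y$ is a combination of $e$, $f$ and, in the cusp case, $\varphi(\rho\beta)=\iota\nu(\rho\beta/2)$. These vectors are part of a basis of the primitive sublattice $\iota(W)$, so $y\in\Lambda_1$.

Modulo $p$, the form on $\Lambda_1$ has $e-\beta$ and $f$ in its radical, and $\Lambda$ has basis $\alpha,h,\beta$. A vector as in the statement is orthogonal to $\beta$ modulo $p$, so its square is congruent to $c^2h^2$ for some $c$. Now use the choice of $p$.
\end{pf}

To construct charts one first chooses the map $\kappa\varphi$. Say that $k\colon\Lambda\to K_\R$ \emph{lifts} a linear map $c\colon\Lambda/2\Lambda\to I/2I$ if for each $x\in\Lambda$ there is an $\hat x\in M$ with
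\[r(\hat x)\equiv c(x)\bmod2W,\qquad\chi(\hat x)=\chi(x),\qquad\kappa(\hat x)=k(x).\]
Lifts can be prescribed independently on the elements of a basis. They form a coset of $\Hom(\Lambda,K_0)$, where $K_0=\ker r\cap\ker\chi$ is a lattice of full rank in $K_\R$.

An \emph{ordinary system} is a finite set $\KK$ consisting of one lift of each injective $c$. A \emph{cusp system} at $\rho$ consists of one lift $k$, with $k(\rho\beta)=0$, of each $c$ with kernel $\{0,\beta\}$. Put $\HH(\KK)=\bigcap_{k\in\KK}\HH(k)$. The next lemma is where wall vectors enter.

\begin{lemma}\label{cover}
Every line in $\HH$ which is not spanned by a wall vector lies in $\HH(\KK)$ for some ordinary system. For each $\rho\in\Gamma(\mu)$ there is a cusp system $\KK$, and $\rho\exp(ith)$ lies over $\HH(\KK)$ for $t\gg0$.
\end{lemma}

\begin{pf}
If the line $\R w$ is irrational, the values of $\Hom(\Lambda,K_0)$ at $w$ are dense in $K_\R$. So every $c$ has lifts with $k(w)$ arbitrarily small. If the line is spanned by a primitive $a\in\Lambda$, Lemma \ref{roots} gives lifts with $|k(a)|^2=2+|\chi(a)|^2/m$. This is less than $-a^2$ unless $a$ is a wall vector.

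Cusp systems exist because $\rho\beta$ is primitive and is killed by $c$ and $\chi$. The orthogonal of $\rho\exp(ith)$ is spanned by $w=\rho(\alpha+\frac12t^2h^2\beta)$. Here $w^2=-t^2h^2$, while $k(w)$ is independent of $t$.
\end{pf}

\begin{lemma}\label{build}
Let $\Lambda_1$ be an enlargement adapted to every member of a system $\KK$. Then there is a chart of the same kind as $\KK$, with $\kappa\varphi\in\KK$, having a frame with enlargement $\Lambda_1$.
\end{lemma}

\begin{pf}
Choose a basis of $\Lambda$ with $(x_1,e)=1$ and $(x_2,e)=(x_3,e)=0$. Since $(\beta,e)$ is even one can take $x_3\equiv\beta$ modulo $2\Lambda$. Put $c(x_i)=u_{i-1}'$ and $b_i=x_i$, except that in the cusp case $c(x_3)=0$ and $b_3=x_3/2$. The $b_i$ are a basis of $\Lambda^\flat$. Let $k\in\KK$ be the lift of $c$, and let $q$ be the bilinear form with $q(x,x)=2x^2+2|k(x)|^2$.

Adding elements of $\iota(W)$ one can take $r(\hat x_i)\in I$. Then \eqref{norm} gives
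\[q(x_i,x_j)=2\big((x_i,x_j)-(\hat x_i,\hat x_j)\big).\]
The map $\chi$ determines the pairing modulo $\Z$ and squares modulo $2\Z$. So $q(x_i,x_j)$ is even, and divisible by four if $i=j$. In the cusp case $q(\rho\beta/2,x)=(\rho\beta,x)$. In both cases, therefore, $q$ is an even integral form on $\Lambda^\flat$. Define
\begin{gather*}
\nu(b_i)=u_{i-1}'+\tfrac12q(b_i,b_i)u_{i-1}+\sum_{j<i}q(b_i,b_j)u_{j-1},\\
\bar e=u_0,\qquad\bar f=u_3'+\tfrac14f^2u_3+\sum_j(b_j,f)u_{j-1}.
\end{gather*}
Together with $u_1,u_2,u_3$ these five vectors form a basis of $W$. Also $\nu\equiv c$ modulo $2$ on $\Lambda$, so
\[\varphi(x)=\tfrac12\iota\nu(x)+k(x)\in\hat x+\iota(W)\]
lies in $M$ and has the correct value of $\chi$. The formulae are arranged so that $\varphi$, with $e\mapsto\iota\bar e$ and $f\mapsto\iota\bar f$, is an isometric embedding of $\Lambda_1$.

By adaptedness the five vectors span a space of signature $(2,3)$, and it contains $H^0\oplus H^4$. Choose a rational positive plane in its orthogonal complement, which lies in $H^2$. By surjectivity of the period map for two-dimensional tori, this is the period plane of an abelian surface $A$ of Picard number four on which the five vectors are algebraic. The three-dimensional space $\nu(\Lambda_\R)$ contains a positive plane and lies in a space of signature $(2,4)$. So it has signature $(2,1)$, and $\HH_\varphi$ is nonempty. Finally conjugate $A$ if necessary.
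\end{pf}

\begin{lemma}\label{reframe}
Suppose a chart has a frame, and $\HH_\varphi$ meets $\HH(\KK)$ for a system $\KK$. Then the chart has another frame $(\bar e',\bar f')$ whose enlargement is adapted to every member of $\KK$. The flag $\QQ\bar e'\subset\QQ\bar e'+\QQ\bar f'$ can be taken outside any given proper Zariski closed set of flags of this type.
\end{lemma}

\begin{pf}
Adaptedness makes sense for real pairs $(\bar e',\bar f')$, and is an open condition on the plane they span. Take $\R w\in\HH_\varphi\cap\HH(\KK)$. The space $\nu(w)^\perp\subset W_{\alg}\otimes\R$ has signature $(2,3)$, so it contains an isotropic plane. This plane pairs nondegenerately with the positive plane $\nu(w^\perp)$. The associated five-dimensional form is therefore a sum of two hyperbolic planes and a line of square $w^2+|k(w)|^2<0$. Moving the second vector slightly so that its square becomes positive, one obtains a nonempty open set of adapted real flags. Remove the given closed set. It remains to meet the integral conditions.

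Choose a general integral isotropic vector $v\in W_{\alg}$ whose line begins a flag in this open set, and a general integral $\lambda\in v^\perp$. Let $T_s$ be the Eichler transvection defined by $v$ and $s\lambda$. Then
\[\bar e'=T_s\bar e=\bar e+sa+s^2b,\]
where $b$ is a nonzero multiple of $v$, and $\bar e,a,b$ span the same space as $\bar e,\lambda,v$. By generality this space injects into both $W_{\alg}/\nu(\Lambda^\flat)$ and $\Hom(\Lambda,\Z)$ after tensoring with $\QQ$. In each of these rank three groups $\bar e$ is primitive, and $\bar e,a,b$ generate a subgroup of finite index. If $s$ is divisible by both indices then $\bar e'$ is primitive in both groups. Take $s$ large and also divisible by $\mu$.

Now put $\bar f'=T_s\bar f+\mu y$, where $y\in W_{\alg}$ is orthogonal to $\bar e'$. Since $\la\bar e',\nu\Lambda\ra=\Z$, these vectors $y$ surject onto $W_{\alg}/(\nu\Lambda^\flat+\Z\bar e')\cong\Z^2$. The image of $T_s\bar f$ there is primitive modulo $\mu$. Primitive vectors have positive density in such a congruence class, within any open cone. So one can find $\bar f'$ with primitive image in any given open cone of $\bar e'^\perp$. Choose the cone so that the flag lies in the open set, with the sign that gives condition (c) for an enlargement. Condition (b) holds because $(\bar e',\bar f')\equiv(\bar e,\bar f)$ modulo $\mu$.
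\end{pf}

\section{Continuation of stability conditions}

In this section I prove Theorem \ref{main}. The first two lemmas turn a chart into a family of stability conditions on a very general polarised variety. The next two compare these families with each other and with the large volume limit. For an ordinary chart put $\rho=1$.

\begin{lemma}\label{views}
\begin{itemize}
\item[(a)] For any chart there is a symmetry $(\Theta_0,g_0)$ such that $g_0\varphi\rho$ takes $\alpha$ to $\alpha$, $\beta$ to $\beta$, and $h$ into the positive cone of $X_A$. For a cusp chart it can be taken special.
\item[(b)] For any frame there is a special symmetry $(\Theta_1,g_1)$ such that $g_1(e)=\beta$, the span of $g_1(\Lambda_1)$ contains $\alpha$, and $g_1(f)$ is a positive multiple of an orbi-ample class modulo $\beta$.
\end{itemize}
\end{lemma}

\begin{pf}
A vector $x\in M_{\alg}$ with $(x,\beta)=-1$ and $\chi(x)=n-1$ has the form $\alpha+\lambda+c\beta$ with $\lambda\in\NS(X_A)$. A line bundle twist moves it into $\alpha+\QQ\beta$.

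(a) It is enough to move $\varphi(\rho\beta)$ to $\beta$. One then applies the remark just made to the image of $\rho\alpha_0$. The image of $h$ lies in the positive cone, and not in its negative, because $\pi(Q)\subset\Per$. For a cusp chart use Proposition \ref{orbifold}(b) with $u=\nu(\rho\beta/2)$, which pairs to $-1$ with $\nu(\rho\alpha_0)$.

For an ordinary chart, the isotropic vector $\varphi(\beta)\in M_0$ pairs to $-2$ with $\varphi(2\alpha_0)\in M_0$. It also has odd pairing with some class in $\ker r\cap\tH(S,\Z)$, and these classes are algebraic. For otherwise, by unimodularity, its component in $\tH(S,\Z)$ would lie in $2\tH(S,\Z)+\iota(W)$, forcing $\nu(\beta)\in2W$. So $\varphi(\beta)$ has divisibility one in the algebraic part of $M_0$. As $S$ has Picard number twenty, $\NS(S)$ contains a hyperbolic plane. Eichler's criterion and (B) now give the symmetry.

(b) Apply Proposition \ref{orbifold}(b) to $\bar e$. Since $(e,\alpha_0)\equiv-1$ modulo $m$ and $(e,\Lambda)=\Z$, there is an $x\in\alpha_0+m\Lambda$ with $(x,e)=-1$. Apply the first remark to its image. The vector $\psi(\bar f)$ is ample or anti-ample modulo $u_0$. Condition (c) for an enlargement and the inclusion $\pi(Q)\subset\Per$ show that it is ample.
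\end{pf}

Fix a chart with a frame, and fix $g_0$. Take a second frame, with enlargement $\Lambda_1'$. Let $g_1$ and $g_1'$ be the symmetries attached to the two frames. Each of $g_0,g_1,g_1'$ comes with a distinguished class of positive square on $X_A$, namely the image of $\rho h$ or the orbi-ample class. These classes need not be ample on $X_A$, and a preliminary deformation is needed to make them so.

\begin{lemma}\label{prelim}
Suppose the flag of the second frame avoids a certain proper Zariski closed set. Then there is a subspace $V\subset M_{\alg}\otimes\QQ$ containing $\Lambda_1+\Lambda_1'$, such that each of $g_0,g_1,g_1'$ defines a $V$-marking of $X_A$, and in each case the distinguished class is ample on $X_A^V$.
\end{lemma}

\begin{pf}
Fix a compact ball in the ample cone. Finitely many wall divisors $b$ have a hyperplane meeting a segment from this ball to $g_0\varphi(\rho h)$. Let $\mathcal B$ be the finite set consisting of the corresponding vectors $g_0^{-1}(b)$, and of all nonzero $\kappa(x)$ with $x\in M$ and $|\kappa(x)|^2\leq B$. No element of $\mathcal B$ lies in the span of $\Lambda_1$. For those of the first kind this follows from Lemma \ref{nowalls}, since an integral class lies in $M$ modulo $\QQ\beta$. For the others it holds because $r$ is injective on $\Lambda_1$.

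For $b\in\mathcal B$, the kernel of $\kappa$ on the span of $\Lambda_1$ and $b$ has dimension at most four, by Lemma \ref{nowalls}. It lies in the six-dimensional space $\iota(W_{\alg})_\QQ$. For a general second frame the plane spanned by $e'$ and $f'$ meets it in zero, and then $b$ is not in the span of $\Lambda_1+\Lambda_1'$.

Now adjoin the preimages under $g_0,g_1,g_1'$ of three general ample classes. Take the first in the ball. Take the other two so near the distinguished classes that any wall meeting the segment between them contains the distinguished class. The resulting space $V$ has dimension at most ten, and still avoids $\mathcal B$.

By (W) it remains to see that no wall divisor $b$ in the image of $V$ has a hyperplane meeting the relevant segment. For $g_0$ this holds by construction. For $g_1$ or $g_1'$, the class $b$ would be orthogonal to an orbi-ample class. All such classes are nef and they fill an open cone in $\NS(A)_\R$, so $b$ would be orthogonal to all of them. Then $r(b)\in\QQ u_0$, so $b\equiv\kappa(b)$ modulo $\beta$. The preimage of $b$ would thus be congruent to an element of $\mathcal B$ modulo $e$ or $e'$, which is a contradiction.
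\end{pf}

Call a chart with these choices \emph{equipped}. Let $X_2$ be the variety $X_A^V$ for the marking $g_0$. By Lemma \ref{prelim} it is $\Lambda$-marked, so one can form
\[X_\varphi=X_2^\Lambda,\qquad\big((\Theta_0\sigma_y)^V\big)^\Lambda\in\Stab(X_\varphi).\]
By Lemma \ref{torelli}, $X_\varphi$ is a geometric generic member of the polarised family containing $(X,h)$. By Proposition \ref{marked}(a) the displayed stability condition has central charge $Z_{\pi(y)}$.

The fundamental groups of $Q$ and $\Per$ are both generated by an orbit of $\C^*$, so the lift of $\pi$ to universal covers has the same fibres as $\pi$. By Lemma \ref{projection} the family is constant on these fibres, and descends continuously. This gives a map
\[s_\varphi\colon\widetilde\Per|_{\HH_\varphi}\longrightarrow\Stab(X_\varphi)\]
with central charges $Z_\Omega$, where $\widetilde\Per$ is the universal cover of $\Per$. The next lemma is the main step.

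\begin{lemma}\label{compare}
Let $(A,\varphi)$ and $(A',\varphi')$ be equipped charts. Suppose that one of the two frames of each has the same enlargement $\Lambda_1$. Then over a common field there is a marked equivalence $\D(X_\varphi)\cong\D(X_{\varphi'})$ which identifies $s_\varphi$ with $s_{\varphi'}$ over $\HH_\varphi\cap\HH_{\varphi'}$.
\end{lemma}

\begin{pf}
In this proof primes refer to the second chart. Let $Y_2$ be the variety $X_A^V$ for the marking $g_1$ attached to the given frame. Both $X_2$ and $Y_2$ are $\Lambda_1$-marked. Put $X_1=X_2^{\Lambda_1}$ and $Y_1=Y_2^{\Lambda_1}$. Applying Proposition \ref{marked}(c) twice to $\Theta_1\Theta_0^{-1}$ gives a marked equivalence $\D(X_1)\cong\D(Y_1)$, compatible with the families induced from $\sigma_y$.

The variety $Y_1$ is a geometric generic member of the family of Lemma \ref{torelli} for $N=e^\perp/e$, where the orthogonal is taken in $\Lambda_1$. The embedding of $N$ is primitive by Lemma \ref{nowalls}. The same holds for $Y_1'$, so $Y_1\cong Y_1'$ over a common field, compatibly with $N$. One may use the same vector $x$ for both charts in the proof of Lemma \ref{views}(b), since another choice only changes the identification by a line bundle twist. The isomorphism then respects the $\Lambda_1$-markings.

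Choose an isotropic $y\in W_{\alg}\otimes\R$ with $\la y,\bar e\ra=-1$ and $\la y,\bar f\ra=0$. In the second chart, $r(\Lambda_1)$ spans a nondegenerate hyperplane of the algebraic part of $W_\R$. So there is an isotropic algebraic $y'\in W_\C$ which defines the same functional $x\mapsto\la y,rx\ra$ on $\Lambda_1$. Put
\[y_t=y+it\bar f-\tfrac14t^2f^2\,\bar e,\]
and define $y_t'$ likewise. These vectors are isotropic, and $\iota y_t$ and $\iota y_t'$ have the same projection to $\Lambda_1\otimes\C$. The stability conditions they induce on $Y_1$ therefore have the same central charge.

The isometry $\psi$ underlying $g_1$ takes $y_t$ to $e^{z_t}$, where $z_t/t$ converges to $i$ times an ample class. Let $H$ be the orbi-ample line bundle of Lemma \ref{views}(b). By Proposition \ref{orbifold}, for each $k$ the family $\Theta_1\sigma_{y_t}$ is $H^k$-large for $t\gg0$. This passes to $Y_1$ by Theorem \ref{gen}, and $H$ is ample there. So the induced family on $Y_1$ tends to large volume, by Lemma \ref{oneample}. The same is true for $y_t'$. By Proposition \ref{unique} the two agree for $t\gg0$, up to an even shift.

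Composing with this shift gives a marked equivalence $\D(X_1)\cong\D(X_1')$ matching the stability conditions induced by $y_t$ and $y_t'$ for one large $t$. By Proposition \ref{marked}(b) and (c) it induces a marked equivalence $\D(X_\varphi)\cong\D(X_{\varphi'})$ under which $s_\varphi$ and $s_{\varphi'}$ agree at a point over $\pi(y_t)$. The set $\HH_\varphi\cap\HH_{\varphi'}$ is convex, so its preimage in $\widetilde\Per$ is connected. Hence they agree on all of it.
\end{pf}

\begin{lemma}\label{cusp}
Take an equipped cusp chart at $\rho$, with $g_0$ special, one of whose frames has $(e,\rho\beta)\neq0$. Then the family $s_\varphi(\rho\exp(ith))$ on $X_\varphi$ tends to large volume.
\end{lemma}

\begin{pf}
Identify $\Lambda$ with its image under $g_0\varphi\rho$. Up to scale, the vectors $g_0\iota y$ with $y\in Q$ are the $\exp(\zeta)$ with $\zeta=z_1+z'$, where $z_1$ is a fixed rational class and $\operatorname{Im}z$ is ample on $A$. Such a vector projects to $\exp(ith)$ precisely when
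\[(\zeta/t,h)=ih^2,\qquad(\zeta/t)^2=-h^2.\]
Let $h_1$ be the projection of $h$ to the image of $\NS(A)_\R$. It comes from an ample class of $A$. Moreover $h_1^2>h^2$, because the kernel of $\kappa\varphi$ is spanned by $\rho\beta$. At $t=\infty$ the equations have the solution $\zeta/t=i(h^2/h_1^2)h_1+\tau$, where $\tau$ is a real vector in the image of $\NS(A)_\R$, orthogonal to $h_1$, of square $(h^2)^2/h_1^2-h^2<0$. Their differentials are independent there since $\tau\neq0$. So there are solutions for all large $t$, with $z/t$ convergent. By Proposition \ref{orbifold} the corresponding $\Theta_0\sigma_y$ are $H$-large for $t\gg0$, for every orbi-ample $H$.

The vector $(e,\rho\beta)f-(f,\rho\beta)e$ lies in $\Lambda_1\cap\iota(W)$, has positive square, and is orthogonal to $\rho\beta$. Hence some orbi-ample $H$ extends to $X_1=X_2^{\Lambda_1}$. By Lemma \ref{nowalls} this variety has no wall divisors, so $H$ is ample on it. By Lemma \ref{oneample} the induced family on $X_1$ tends to large volume. The same lemma, with Theorem \ref{gen} and Proposition \ref{marked}(b), gives the result on $X_\varphi=X_1^\Lambda$.
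\end{pf}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a cusp system $\KK_0$ at $\rho=1$, and choose $t_0$ such that $\exp(ith)$ lies in $\Per_0$ and over $\HH(\KK_0)$ for $t\geq t_0$. Fix $\R w\in\HH(\KK_0)$. Take $f^2=4\mu$. Choose the functionals $(e,-)$ and $(f,-)$ on $\Lambda$ in the required congruence classes, with the first primitive and $(e,\beta)\neq0$, so that $-e$ and $f$ project to very long vectors whose directions are close to an oriented basis of $w^\perp$. The first paragraph of the proof of Lemma \ref{reframe} shows that this enlargement is adapted to $\KK_0$. Lemma \ref{build} gives a cusp chart $\varphi_0$, and Lemmas \ref{reframe} and \ref{prelim} equip it.

The varieties $X_{\varphi_0}$ and $X$ both lie over the generic point of the same component of the moduli space over $\bar\QQ$. So however the base field $F$ of $X_{\varphi_0}$ is enlarged, there is an isomorphism $F\cong\C$ taking one polarised variety to the other. This preserves the $Z_\Omega$ and the notion of tending to large volume. Part (a) now follows from Lemma \ref{cusp} and Proposition \ref{unique}.

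For (b), the map $\Sigma\to\Per_0$ is a local homeomorphism of connected manifolds. It is therefore enough to lift every path in $\Per_0$ starting at $\exp(it_0h)$ to a path starting at $\sigma_{t_0}$. By Lemma \ref{cover} one can cut the path into pieces lying over $\HH(\KK_0),\HH(\KK_1),\dots,\HH(\KK_l)$, where the $\KK_i$ with $i\geq1$ are ordinary systems.

Construct charts $\varphi_i$ with $\kappa\varphi_i\in\KK_i$ inductively, starting from $\varphi_0$ with its first frame. Given $\varphi_i$ with one frame, use Lemma \ref{reframe} to choose a general second frame adapted to $\KK_{i+1}$, and equip the chart by Lemma \ref{prelim}. Then use Lemma \ref{build} to obtain $\varphi_{i+1}$, with a frame having the same enlargement. Equip the last chart arbitrarily.

By Lemma \ref{compare}, over one field $F$ there are marked equivalences
\[\D(X_{\varphi_0})\cong\D(X_{\varphi_1})\cong\cdots\cong\D(X_{\varphi_l})\]
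under which consecutive families $s_{\varphi_i}$ agree on their overlaps. Together these lift the path to $\Stab(X_{\varphi_0})$, and hence to $\Stab(X)$. By Lemma \ref{cusp} and the uniqueness in (a), after an even shift $s_{\varphi_0}$ agrees with $\sigma_t$ for $t\gg0$, and so for all $t\geq t_0$. The lift thus starts at $\sigma_{t_0}$.
\end{proof}

\section{Autoequivalences}

It remains to prove Theorem \ref{auto}. The idea is that each sheet of $\Sigma$ over a $\Gamma(\mu)$-translate of the large volume region is the large volume limit of a Fourier-Mukai partner of $X$.

\begin{prop}\label{partner}
Let $\rho\in\Gamma(\mu)$, and let $\tau_t$ be any lift to $\Sigma$ of the ray $\rho\exp(ith)$, $t\geq t_0$. There are a polarised variety $(X',h')$ of $K3^{[n]}$-type and Picard number one, with $h'^2=h^2$, and an equivalence $\Phi\colon\D(X')\to\D(X)$, such that $Z_{\rho\Omega}\circ\Phi=Z_\Omega$ and $\Phi^{-1}\tau_t$ tends to large volume.
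\end{prop}

\begin{pf}
Join $\sigma_{t_0}$ to $\tau_t$ by a path in $\Sigma$, with $t$ large. Run the construction in the proof of Theorem \ref{main} on the image of this path, but take the last system to be a cusp system at $\rho$. The condition $(e,\rho\beta)\neq0$ is Zariski open, so it can be imposed on the last enlargement. Let $X'$ be the last variety $X_{\varphi_l}$, transported by the isomorphism $F\cong\C$. By uniqueness of lifts, $s_{\varphi_l}$ corresponds to $\tau_t$ along the ray. Now apply Lemma \ref{cusp}.
\end{pf}

\begin{proof}[Proof of Theorem \ref{auto}]
The variety $X$ has only finitely many Fourier-Mukai partners of $K3^{[n]}$-type \cite[Section 9]{Be}. Suppose two lifted rays, lying over the translates by $\rho_1$ and $\rho_2$, give isomorphic partners in Proposition \ref{partner}. By Proposition \ref{unique}, after an even shift the pair $(\Phi_2\Phi_1^{-1},\rho_2\rho_1^{-1})$ takes the first ray to the second. It therefore preserves $\Sigma$ and belongs to $G$. So $G$ has finitely many orbits on the preimage of $\Gamma(\mu)\exp(it_0h)$. Since $\Gamma(\mu)$ has finite index in $\Gamma$ and $\Sigma\to\Per_0$ is a covering, the same holds over every $\Gamma$-orbit. Restricting to isotropic $\Omega$ and dividing by the action of $\C$ gives the last statement.
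\end{proof}

\end{document}
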